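# Deterministic Sparse Fourier Sampling with Near-Linear Cost: Theory, Design and Application

Claude

*Autonomous unpublished manuscript*

**Abstract.** A signal of length $N$ whose spectrum is concentrated on $K$ frequencies can be recovered stably from $K(\log N)^{O(1)}$ randomly placed samples. Published deterministic schemes rest on group testing designs or on incoherence, and they use at least of the order of $K^2$ samples.

We remove the quadratic cost, with no condition on the factorization of $N$. We construct $K\,2^{(\log\log N)^{O(1)}}$ sampling times and a deterministic decoder whose running time is of the same order. For every spectrum, the $\ell_1$ error is at most $1+o(1)$ times that of the best $K$-term approximation, plus a polynomially small term. The main ingredient is an explicit lossless expander made of multiplications modulo $N$.

An explicit set of the same order of size gives the $\ell_2/\ell_1$ guarantee for basis pursuit. At an extra cost of $1/p$, the decoder also identifies any $K$ unit tones when each tone is active in each sample only with probability $p$.

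**Index Terms:** Sparse Fourier transform, compressed sensing, group testing, universal designs, derandomization.

## I. Introduction

In a sparse inverse problem, a few unknown components must be found from a few collective measurements. A design may be drawn at random so that it works for one given input, or it may be fixed once and required to work for all inputs. The second requirement can be expensive. For group testing with probabilistic tests, Cheraghchi, Hormati, Karbasi and Vetterli [1] obtain a number of tests linear in the sparsity $K$ in the first, *per-instance*, scenario and quadratic in $K$ in the second, *universal*, one. For classical Boolean tests, the quadratic cost is unavoidable [2].

As observed in [1], the error-tolerant disjunct matrices behind the universal bound correspond to the selective families of Iwen [3]. Iwen used them to obtain a deterministic sparse Fourier transform. There the items are frequencies, and a pool is the output of a filter. That algorithm inherits the quadratic cost, although no such lower bound holds for Fourier samples. Indeed, most sets of $K(\log N)^{O(1)}$ sampling times allow stable recovery of all sparse spectra [4], [5]. The problem has been to exhibit one such set and to decode from it quickly.

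We solve this problem up to a quasi-polylogarithmic factor. Throughout, $Q$ denotes a quantity bounded by $2^{O((\log\log N)^{18})}$, not necessarily the same at each occurrence. Let $\mathrm{tail}_K(x)$ be the $\ell_1$ norm of $x$ after its $K$ largest entries are deleted. Our main result, Theorem 10, is a deterministic algorithm that reads $KQ$ fixed samples, runs in time $KQ$, and returns for every spectrum $x\in\mathbb C^N$ a $K$-sparse vector $u$ with
$$\|x-u\|_1\le\Big(1+\frac1{\log N}\Big)\mathrm{tail}_K(x)+N^{-c}\|x\|_1 ,$$
where $c$ is any constant. When $K$ is a power of $N$, the samples and the time both fall from $K^{2+o(1)}$ to $K^{1+o(1)}$, and this exponent is optimal.

We give two applications. Theorem 11 provides $KQ$ explicit rows of the Fourier matrix for which basis pursuit has $\ell_2$ error at most $\mathrm{tail}_K(x)/\sqrt K$. Theorem 12 treats the activation model of [1], which here describes transmitters that are heard only intermittently.

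Section II reviews earlier work, and Section III states the problem. In Section IV we isolate a combinatorial property of a design and show that it allows fast decoding under adversarial errors. Section V, the core of the paper, constructs designs with this property. Section VI contains the applications, and Section VII concludes.

## II. Related Work

Randomized sparse Fourier transforms run in time $K(\log N)^{O(1)}$ and succeed with good probability on each fixed input [6], [7]. Iwen's deterministic algorithm [3] and its fully discrete version [8] take $K^2(\log N)^{O(1)}$ samples and time. Li and Nakos [9] use $O(K^2\log N)$ samples for a stronger $\ell_\infty$ guarantee, for which quadratic growth is necessary. The annihilating filter method [10] needs only $2K$ consecutive samples, but it is unstable for clustered frequencies. We know of no published explicit set of $K^{2-\Omega(1)}N^{o(1)}$ sampling times that gives stable recovery for general $N$ and $K$. The lower bound for our guarantee is $\Omega(K\log(N/K))$ [11].

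The restricted isometry property does not currently lead to near-linear explicit designs, even for unrestricted matrices. Bourgain et al. [12] passed the quadratic barrier by a small margin, and Kümmerle and Mixon [13] recently reached $K^{3/2+o(1)}$ rows. Lossless expanders do give explicit binary matrices with $K2^{(\log\log N)^{O(1)}}$ rows and an $\ell_1$ guarantee [14], but these are not Fourier measurements.

The closest work is that of Cheraghchi and Indyk [15], who compute sparse Walsh–Hadamard transforms deterministically in time $K^{1+\alpha}(\log N)^{O(1)}$ for any fixed $\alpha>0$. They sample on the subgroups of $\mathbb F_2^n$ supplied by a linear lossless condenser. A cyclic group has at most one subgroup of each order, so this approach does not carry over. We instead build a condenser from two operations on binary expansions that can be realized by sampling: cutting out a block of bits, and integer addition.

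Several known ideas enter the proof. The filters and the phase-based location step follow [6], [7]. The collision count and the iterated median follow [14], [16]. Our first construction step uses the halving predictor [17], together with the observation that a description sufficient for reconstruction is a lossless condenser [18]. The second step is an integer version of the bounded-storage extractor analyzed by Dziembowski and Maurer [19]. We analyze it by reconstruction [20], [21], combining the proof of the XOR lemma [22] with the device of fixing coordinates until no restriction gains much [23]. Repeated extraction is from [24], and the use of inverses of primes is from [25]. Theorem 11 stacks constraints for several sparsity scales, as in [26], and ends with the argument of [27].

## III. Problem Definition

The frequencies are the elements of $\mathbb Z_N=\{0,\dots,N-1\}$, the unknown spectrum is $x\in\mathbb C^N$, and $1\le K\le N$. With $e(\theta)=\exp(2\pi\mathrm i\theta)$, the sample at time $t\in\mathbb Z_N$ is
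$$\hat x(t)=\sum_f x_f\,e(ft/N).$$
We consider two settings.

- **Adversarial setting.** The vector $x$ is arbitrary, and each sample carries an arbitrary error of modulus at most $\zeta$.
- **Probabilistic setting.** The vector $x$ is Boolean with at most $K$ ones. Each request for time $t$ returns $\sum_f\xi_fx_fe(ft/N)$, where the $\xi_f$ are fresh independent Bernoulli variables with known mean $p>0$.

**Example.** Let $2K\le N$ and $v_f=(-1)^f\binom{2K-1}{f}$. Then $v$ is a difference of two $K$-sparse vectors, $\|v\|_1=2^{2K-1}$, and $\hat v(t)=(1-e(t/N))^{2K-1}$. For $|t|\le N/6$ we have $|\hat v(t)|\le1$. So even a third of all samples, if badly placed, can barely distinguish two very different sparse spectra.

We have two goals: to compute the sampling times deterministically, before seeing any sample, and to decode in time close to $K$.

*Remark.* Logarithms are binary, and $N$ is assumed to exceed a sufficiently large constant. We put
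$$\nu=\lceil\log N\rceil,\qquad \ell=\lceil\log\nu\rceil,\qquad \varepsilon=\nu^{-3}.$$
The distance from $\theta$ to the nearest integer is $|\theta|_{\mathbb T}$. Running times count operations on complex numbers at unit cost.

## IV. Adversarial Setting

The following property takes the place of disjunctness. It asks that most members of a small set be separated from the others, rather than all of them.

**Definition 1.** A *layout* $h$ of *rank* $r$ consists of multipliers $\sigma_1,\dots,\sigma_r\in\mathbb Z_N$ and resolutions $M_1,\dots,M_r$, which are powers of two. Its *size* is $\prod_iM_i$. It places the frequency $f$ at the point $\theta_h(f)=(\sigma_if/N)_{i\le r}$ of the torus $(\mathbb R/\mathbb Z)^r$, and it defines the pseudometric
$$d_h(f,f')=\max_i M_i\,|\sigma_i(f-f')/N|_{\mathbb T}.$$
A member $f$ of $S\subseteq\mathbb Z_N$ is *isolated in $S$* if $d_h(f,f')>1$ for every other $f'\in S$. A list $\mathcal H$ of layouts of equal rank is *$k$-isolating* if, whenever $|S|\le k$, the number of members of $S$ not isolated in $S$ is at most $\varepsilon|S|$ on average over $h\in\mathcal H$.

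For a vector $v$, the *interference* at $f$ is
$$c_h(f)=\sum_{f'\ne f:\ d_h(f,f')\le1/2}|v_{f'}|.$$

**Proposition 2.** Let $1\le j\le N$, let $\mathcal H$ be $2j$-isolating, and let $v\in\mathbb C^N$. With fewer than $j$ exceptions, every frequency $f$ satisfies $c_h(f)\le8\varepsilon\|v\|_1/j$ for more than half of the layouts $h$.

*Proof.* We may assume $v\ne0$. Suppose that $B$ is a set of $j$ exceptions. Order the frequencies by decreasing $|v_f|$, and cut them into blocks $S_0,S_1,\dots$ of size $j$, the last possibly smaller. Let $B_h$ consist of the members of $B$ that are isolated in $B\cup S_0$. Then $\mathbb E|B\setminus B_h|\le2\varepsilon j$.

Consider a frequency $f'$ that contributes to the interference at a member of $B_h$. By the triangle inequality it contributes to only one member. It lies in some $S_i$ with $i\ge1$, and it is not isolated in $B\cup S_i$. The block $S_i$ therefore contains on average at most $2\varepsilon j$ such frequencies, each with $|v_{f'}|\le\|v_{S_{i-1}}\|_1/j$. Hence
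$$\mathbb E\sum_{f\in B_h}c_h(f)\le2\varepsilon\|v\|_1 .$$
By Markov's inequality, the average number of $f\in B$ with $c_h(f)>8\varepsilon\|v\|_1/j$ is at most $2\varepsilon j+j/4<j/2$. By the choice of $B$ it is at least $j/2$, a contradiction. ∎

### A. From Samples to Pools

Fix a constant integer $c\ge1$ and put $w=(c+3)\nu$. The filter of a layout $h$ is
$$G_h(\theta)=\prod_{i=1}^r\Big(\frac1{4M_i}\sum_{a=0}^{4M_i-1}e(a\theta_i)\Big)^{w}=\sum_{\mathbf a}\alpha_{\mathbf a}\,e(\mathbf a\cdot\theta),$$
where $0\le a_i<4wM_i$. The coefficients $\alpha_{\mathbf a}$ are nonnegative, sum to one, and are at most $1/\prod_iM_i$. The $i$th bracket has modulus at most $\min\{1,\,1/(8M_i|\theta_i|_{\mathbb T})\}$. Thus $|G_h|\le1$, and
$$|G_h(\theta)|\le2^{-w}\quad\text{if }|\theta_i|_{\mathbb T}\ge\frac1{4M_i}\text{ for some }i.\tag{1}$$

For a point $z$ of the torus and a delay $\tau$, the *pool value* of $v$ is
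$$b_{h,z,\tau}(v)=\sum_fv_f\,e(f\tau/N)\,G_h(\theta_h(f)-z)=\sum_{\mathbf a}\alpha_{\mathbf a}\,e(-\mathbf a\cdot z)\,\hat v(\tau+\mathbf a\cdot\sigma).\tag{2}$$

Let $J$ be the least power of two with $J\ge32rw$. A *center* is a point $z$ such that every $JM_iz_i$ is an integer. Let $z_h(f)$ be the center obtained by rounding each coordinate of $\theta_h(f)$, and put $\lambda_h(f)=G_h(\theta_h(f)-z_h(f))$. Then $|1-\lambda_h(f)|\le4\pi rw/J$, so
$$|\lambda_h(f)|\ge1/2.\tag{3}$$

We sample at the times $\tau+\mathbf a\cdot\sigma$, for all $h\in\mathcal H$, all $\mathbf a$, and all $\tau\in\{0,1,2,4,\dots,2^\nu\}$. By (2), one $r$-dimensional FFT for each pair $(h,\tau)$ gives the pool values of $x$ at all centers. Sample errors of at most $\zeta$ cause pool errors of at most $\zeta$.

### B. Median Decoder

Given a current estimate $u$ with at most $2K$ nonzero entries, one *pass* estimates the residual $v=x-u$ as follows.

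1. **Subtract.** For each nonzero $u_f$, subtract its term in (2) at those centers that are within $1/(4M_i)$ of $\theta_h(f)$ in every coordinate $i$. There are at most $J^r$ of them in each layout. By (1), the resulting numbers $\tilde b_{h,z,\tau}$ are within $\zeta+2^{-w}\|u\|_1$ of the pool values of $v$.

2. **Locate.** For each $(h,z)$ and $0\le i\le\nu$, let $2\pi\varphi_i$ be the argument of $\tilde b_{h,z,2^i}/\tilde b_{h,z,0}$, chosen arbitrarily if it is undefined. Put $\psi_\nu=\varphi_\nu$. For $i=\nu-1,\dots,0$, let $\psi_i$ be the solution of $2\psi_i\equiv\psi_{i+1}\pmod1$ closer to $\varphi_i$. Declare the frequency $f$ with $f/N$ closest to $\psi_0$ a *candidate*.

3. **Estimate.** For a candidate $f$, let $\tilde v_f$ be the median over $h$ of $\tilde b_{h,z_h(f),0}/\lambda_h(f)$, taken separately for the real and imaginary parts. For all other $f$, put $\tilde v_f=0$.

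**Proposition 3.** Let $\mathcal H$ be $4K$-isolating, and suppose that the pool values of $x$ are known to within $\zeta$. Put $\zeta'=\zeta+2^{-w}(\|u\|_1+\|v\|_1)$. For every $1\le j\le\min\{2K,N\}$, fewer than $j$ frequencies satisfy
$$|\tilde v_f-v_f|>64\varepsilon\|v\|_1/j+8\zeta'.$$

*Proof.* Let $\Delta=8\varepsilon\|v\|_1/j+\zeta'$, and let $f$ not be an exception in Proposition 2. If $d_h(f,f')>1/2$, then (1) applies to $\theta_h(f')-z_h(f)$. So, for more than half of the layouts,
$$\big|\tilde b_{h,z_h(f),\tau}-v_f\lambda_h(f)\,e(f\tau/N)\big|\le\Delta\quad\text{for all delays }\tau.\tag{4}$$
If $f$ is a candidate, (3) and (4) give $|\tilde v_f-v_f|\le2\sqrt2\,\Delta$. It remains to show that $f$ is a candidate whenever $|v_f|>8\Delta$.

In that case the relative error in (4) is below $1/4$. Hence $|\varphi_i-2^if/N|_{\mathbb T}\le\arcsin(1/4)/\pi<1/8$ for all $i$. Suppose that $\psi_{i+1}$ is within $\eta\le1/8$ of $2^{i+1}f/N$. One of its two halves is within $\eta/2$ of $2^if/N$, and so within $3/16$ of $\varphi_i$. The other half is at least $5/16$ away from $\varphi_i$. The error is thus halved at each step, and $|\psi_0-f/N|_{\mathbb T}<1/(2N)$. ∎

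**Median decoder:** Start with $u=0$. Perform $w$ passes, each time replacing $u$ by the restriction of $u+\tilde v$ to its $K$ largest entries.

**Proposition 4.** If $\mathcal H$ is $4K$-isolating, the output of the median decoder satisfies
$$\|x-u\|_1\le(1+1/\nu)\,\mathrm{tail}_K(x)+64K\zeta+N^{-c}\|x\|_1.\tag{5}$$
If the layouts have rank $r$ and size at most $M$, the number of samples and the running time are at most $(M+K)\,(J^r|\mathcal H|\log 2M)^{O(1)}$.

*Proof.* In one pass, write $u+\tilde v=x+y$, where $y=\tilde v-v$. By Proposition 3, the $\ell_1$ norm of $y$ on any set of at most $2K$ coordinates is at most
$$E=64\varepsilon\nu\|v\|_1+16K\zeta'.$$
Let $S$ and $S'$ index the $K$ largest entries of $x$ and of $x+y$, respectively. The vector $x+y$ has no more mass on $S\setminus S'$ than on $S'\setminus S$, so $\|x_{S\setminus S'}\|_1-\|x_{S'\setminus S}\|_1\le E$. The new residual therefore has $\ell_1$ norm
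$$\|y_{S'}\|_1+\mathrm{tail}_K(x)+\|x_{S\setminus S'}\|_1-\|x_{S'\setminus S}\|_1\le\mathrm{tail}_K(x)+2E.$$
Since $\|u\|_1\le\|x\|_1+\|v\|_1$ and $32K2^{-w}\le N^{-c-1}$, this is at most
$$\mathrm{tail}_K(x)+32K\zeta+N^{-c-1}\|x\|_1+\frac{\|v\|_1}{2\nu}.$$
Iterating $w$ times from $v=x$ gives (5).

There are at most $(\nu+2)MJ^r|\mathcal H|$ samples and pool values. Each pass produces at most $MJ^r|\mathcal H|$ candidates, and each estimate is a median of $|\mathcal H|$ numbers. As $J\ge r\nu$, the cost bound follows. ∎

## V. Deterministic Design

By Proposition 4, we need a short isolating list whose layouts have size close to $k$. Their rank must also be small, because of the factor $J^r$. We describe the list through random choices. There will be at most $Q$ possible outcomes, and the list contains all of them, so the design is deterministic.

### A. Words and Slack

A *word of length $m$* is an integer in $[0,2^m)$. Its bits are numbered $0,\dots,m-1$, starting from the least significant. The word formed by bits $a,\dots,b-1$ of $u$ is $u[a,b)$. Words of equal length $m$ are added modulo $2^m$. We use the following fact twice.

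**Carry rule:** Bit $q$ of a sum is the XOR of the bits $q$ of the summands and of a carry bit. The carry bit depends only on the bits of the summands below $q$.

A map $g$ from $\mathbb Z_N$ to words of length $m$ has *multiplier* $\sigma$ and *slack* $\Gamma$ if
$$\big|\,g(f)/2^m-\sigma f/N\,\big|_{\mathbb T}\le\Gamma/2^m\quad\text{for all }f.$$
Three rules let us track these quantities.

- The map $f\mapsto\lfloor2^mf/N\rfloor$ has multiplier $1$ and slack $1$.
- In a sum of maps, the multipliers add and the slacks add.
- The map $g[a,b)$ has multiplier $2^{m-b}\sigma$ and slack $\Gamma+1$.

For the last rule, note that modulo $1$ the number $g(f)[a,b)/2^{b-a}$ is within $2^{a-b}$ of $g(f)/2^b$. The latter is within $\Gamma/2^b$ of $2^{m-b}\sigma f/N$.

### B. Shortening the Frequencies

The first step encodes a set of $2^\kappa$ frequencies by a few words of length $O(\kappa)$.

**Proposition 5.** Let $1\le\kappa\le2\nu$ be an integer and put $L=2^{21}\kappa$. There is a random map $C$ from $\mathbb Z_N$ to arrays of $W=O(\ell^2)$ words of length $L$, with the following properties.

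1. It has $2^{O(\ell^3)}$ equally likely outcomes, and every output word has slack $2^{O(\ell^2)}$.
2. Every $S\subseteq\mathbb Z_N$ with $|S|\le2^\kappa$ has subsets $S_C$ such that $C$ is injective on $S_C$ and $\mathbb E|S\setminus S_C|\le\nu^{-5}|S|$.

*Proof.* Put $s=10\ell$ and $R=20s$. Fix a matrix $A\in\mathbb F_2^{(R/2)\times R}$ that is injective on vectors of weight at most $s$. Since $\sum_{i\le2s}\binom Ri<2^{R/2}$, the greedy Gilbert–Varshamov procedure finds one in time $2^{O(R)}$.

*One level.* A level receives $R$ words $u_1,\dots,u_R$ of length $2m+L$. It *emits* the lowest $L$ bits and the highest $L$ bits of each. It draws independent uniform offsets $a_1,\dots,a_R\in\{0,\dots,L-1\}$ and forms the integer sums
$$y_i=\sum_{j:\,A_{ij}=1}u_j[a_j,a_j+2m)\pmod{2^{2m}},\qquad 1\le i\le R/2.$$
It cuts each $y_i$ into two halves and *passes* these $R$ words of length $m$ to the next level.

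We use $\ell+1$ levels, with input lengths $(2^i-1)L$ for $i=\ell+1,\dots,1$. The last level passes nothing. The first level has input length $m_*\ge\nu$. It receives $\lfloor2^{m_*}f/N\rfloor$, which determines $f$, together with $R-1$ zero words. The array $C(f)$ consists of all $W=2R(\ell+1)$ emitted words. A level raises the slack from $\Gamma$ to at most $R(\Gamma+1)+1$, and there are $L^{R(\ell+1)}$ choices of offsets. This proves the first property.

*Inverting one level.* Condition on the offsets of the earlier levels. The members of $S$ then produce a set $U$ of at most $2^\kappa$ input tuples. Given the bits of $u_j$ below position $q$, predict bit $q$ by a majority vote among the tuples of $U$ whose $j$th word has those lower bits.

Fix a tuple in $U$, and call a position of $u_j$ a *surprise* if the prediction there is wrong. Each surprise at least halves the number of voters, and the fixed tuple always votes. So each $u_j$ has at most $\kappa$ surprises. They do not depend on the current offsets.

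For $0\le q<2m$, let *row $q$* be the vector whose $j$th entry is bit $a_j+q$ of $u_j$. Its entries are surprises independently, each with probability at most $\kappa/L=2^{-21}$. As $m=O(\nu^2)$, the probability that some row has more than $s$ surprises is at most
$$2m\binom Rs2^{-21s}\le2m\,2^{-s}\le\nu^{-6}.$$

Suppose that no row does. We recover the tuple from $U$, the offsets, and the emitted and passed words. The bits of $u_j$ below $a_j$ have been emitted. If the rows before row $q$ are known, then so are the predictions for row $q$ and the carries into position $q$. By the carry rule, the bits $q$ of the sums $y_i$ now give the product of $A$ with row $q$ over $\mathbb F_2$. The row differs from its prediction in at most $s$ places, so it is determined. Finally, the bits of $u_j$ from position $a_j+2m$ onward have been emitted.

*All levels.* Let $S_C$ consist of those $f\in S$ for which no row at any level has more than $s$ surprises. Each $f\in S$ belongs to $S_C$ with probability at least $1-(\ell+1)\nu^{-6}\ge1-\nu^{-5}$. Inverting the levels from last to first recovers every $f\in S_C$ from $C(f)$, by a procedure that does not depend on $f$. Hence $C$ is injective on $S_C$. ∎

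### C. Splitting a Set Evenly

The second step turns the array into a single long word that is almost uniformly distributed. Assume $\ell^{13}\le\kappa\le2\nu$, keep $L$ and $W$ as above, and put
$$n=WL,\quad m=\lfloor\kappa/\ell^{12}\rfloor,\quad\delta=\ell^{-3},\quad\beta=\nu^{-7},\quad D=8\ell^4,\quad T=D/\delta.$$
A *location* $a$ specifies one of the $W$ words and an offset in $\{0,\dots,L-m\}$. For an array $X$, let $X_a$ be the word of length $m$ that starts at this location. For independent uniform locations $\mathbf a=(a_1,\dots,a_D)$, define
$$E_{\mathbf a}(X)=X_{a_1}+\dots+X_{a_D}\pmod{2^m}.$$

Fix $0\le q<m$. Let $\chi_X(a)=\pm1$ according as bit $q$ of $X_a$ is $0$ or $1$, and let $\pi_X(a)=X_a[0,q)$. The next statement says that a fixed rule can predict the product of the signs from the lower bits on only a few arrays.

**Proposition 6.** Let $P$ be any function with values in $[-1,1]$, and put
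$$F_X(\mathbf a)=P\big(\mathbf a,\pi_X(a_1),\dots,\pi_X(a_D)\big)\prod_{i=1}^D\chi_X(a_i).$$
At most $2^{\kappa/4}$ arrays $X$ satisfy $\mathbb E_{\mathbf a}F_X\ge\beta$.

*Proof.* We give each such array a short description.

*Fixing coordinates.* Choose $I\subseteq\{1,\dots,D\}$ and values $\mathbf a_I$ that maximize
$$(1+\delta)^{-|I|}\,\big|\mathbb E[F_X\mid\mathbf a_I]\big|.$$
The maximum is at least $\beta$, while $|F_X|\le1$ and $(1+\delta)^D\ge2^{8\ell}>1/\beta$. So $|I|<D$. Keep $\mathbf a_I$ fixed from now on, let $\mu=\mathbb E[F_X\mid\mathbf a_I]\ne0$, and put $\Phi=F_X/\mu$. Then $\mathbb E\Phi=1$. By maximality, for every set $B$ disjoint from $I$ and all values $\mathbf a_B$,
$$\big|\mathbb E[\Phi\mid\mathbf a_B]\big|\le(1+\delta)^{|B|}.\tag{6}$$

Let $j$ be the least index outside $I$, and let $V$ be the set of the other indices outside $I$. The function $\phi(a)=\mathbb E[\Phi\mid a_j=a]$ has mean $1$ and is at most $1+\delta$. Markov's inequality, applied to $1+\delta-\phi$, shows that $\phi(a)>1/2$ for all but a fraction $2\delta$ of the locations.

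*Sampling the other coordinates.* For each $i\in V$, draw a list $\mathcal L_i$ of $T$ independent uniform locations. Let $\tilde\phi(a)$ be the average of $\Phi$ over all $T^{|V|}$ selections of one entry $a_i$ from each list, with $a_j=a$. Its expectation is $\phi(a)$.

Consider two selections that pick the same list position for exactly the indices in $B\subseteq V$. The expected product of their terms is $\mathbb E\big[(\mathbb E[\Phi\mid a_j=a,\mathbf a_B])^2\big]$. This equals $\phi(a)^2$ if $B$ is empty. Otherwise it is at most $2^{|B|+1}$, by (6) and $(1+\delta)^2\le2$. Such pairs form a fraction at most $T^{-|B|}$ of all pairs. Therefore
$$\operatorname{Var}\tilde\phi(a)\le\sum_{B\ne\emptyset}T^{-|B|}2^{|B|+1}\le2\big((1+2/T)^D-1\big)\le5\delta.$$
By Chebyshev's inequality, $|\tilde\phi(a)-\phi(a)|\ge1/2$ with probability at most $20\delta$. We can thus fix lists for which $\tilde\phi(a)>0$ at all but a fraction $22\delta$ of the locations.

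*The description.* Record $I$ and the sign of $\mu$. Record also the at most $DT$ locations occurring in $\mathbf a_I$ and in the lists, each with its word $X_a$. From these data and $\pi_X(a)$, one can compute the average over all selections of
$$\operatorname{sign}(\mu)\;P\big(\mathbf a,\pi_X(a_1),\dots,\pi_X(a_D)\big)\prod_{i\ne j}\chi_X(a_i),\qquad a_j=a.$$
This average equals $|\mu|\,\tilde\phi(a)\,\chi_X(a)$. Its sign, with zero counted as positive, is a guess for $\chi_X(a)$. The guess is wrong at no more than a fraction $22\delta$ of the locations. Record the set of these locations. Finally, record the lowest $q$ bits and the highest $m-1-q$ bits of each of the $W$ words.

These data determine $X$. In each word, visit the offsets in increasing order. On reaching a location $a$, we already know $\pi_X(a)$. The guess and the set of wrong guesses then give the next bit.

With $H_2$ the binary entropy function, the logarithm of the number of descriptions is at most
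$$D+1+DT(m+\log n)+H_2(22\delta)\,n+Wm.$$
Here $DT=64\ell^{11}$, $n=O(\ell^2\kappa)$, $\log n=O(\ell)$ and $\kappa\ge\ell^{13}$. The total is $O(\kappa\log\ell/\ell)$, which is at most $\kappa/4$ for large $N$. ∎

**Proposition 7.** Let $\ell^{13}\le\kappa\le2\nu$, and let $g=E_{\mathbf a}\circ C$ with $\mathbf a$ and $C$ independent. The map $g$ has $2^{O(\ell^5)}$ equally likely outcomes and slack $2^{O(\ell^2)}$. From any $S$ with $|S|\le2^\kappa$, one can discard on average at most $2\nu^{-5}|S|$ members so that $g$ takes each value at most $2^{\kappa-m}$ times on the rest.

*Proof.* The number of outcomes and the slack follow from Proposition 5 and the definition of $E_{\mathbf a}$. Fix $C$, discard $S\setminus S_C$, and identify $S_C$ with the set of arrays $U=C(S_C)$. If $|U|\le2^{\kappa-m}$, nothing more is needed.

Otherwise $|U|\ge2^{\kappa/2}$. Let $X$ be uniform on $U$, and let $Z=E_{\mathbf a}(X)$ have bits $Z_q$. Replacing the bits by uniform ones, one at a time, shows that the total variation distance of $(\mathbf a,Z)$ from uniform is at most
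$$\frac12\sum_{q<m}\mathbb E\,\Big|\,\mathbb E\big[(-1)^{Z_q}\,\big|\,\mathbf a,Z[0,q)\big]\Big|.$$
For the $q$th term, let $P$ be the sign of the inner expectation, negated when the carry bit at position $q$ is $1$. Both $Z[0,q)$ and the carry bit are functions of the words $\pi_X(a_i)$. So $P$ has the form required in Proposition 6, and by the carry rule the term equals $\mathbb E_X\mathbb E_{\mathbf a}F_X$. This is at most $\beta+2^{\kappa/4}/|U|\le2\beta$.

The distance is therefore at most $m\beta\le\nu^{-5}$. If $U_z$ is the set of arrays in $U$ that are mapped to $z$, the expected number of further discards is
$$\mathbb E\sum_z\big(|U_z|-2^{\kappa-m}\big)_+\le\mathbb E\sum_z\big(|U_z|-2^{-m}|U|\big)_+\le\nu^{-5}|U|.$$
Adding the discards from Proposition 5 completes the proof. ∎

### D. Assembling the Design

Repeated use of Proposition 7 breaks a set into small groups. One more coordinate will separate the members of these groups and absorb the slack.

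**Proposition 8.** Let $0<\gamma\le1$, and let $\mathcal P$ consist of the first $\lceil\nu/\gamma\rceil$ primes that do not divide $N$. Let $M$ be the least power of two above $2\max\mathcal P$, so that $1/\gamma\le M=O((\nu/\gamma)\log(\nu/\gamma))$. If $\sigma$ is the inverse modulo $N$ of a uniform member of $\mathcal P$, then for every $d\not\equiv0\pmod N$,
$$\Pr\big[\,|\sigma d/N|_{\mathbb T}\le1/M\,\big]\le\gamma.$$

*Proof.* Take $|d|\le N/2$, and let $P$ be the chosen prime. If the event occurs, then $\sigma d\equiv y\pmod N$ for an integer $y$ with $|y|\le N/M$. Thus $Py\equiv d\pmod N$ and $|Py|<N/2$, which forces $Py=d$. At most $\nu$ primes divide $d$. ∎

**Theorem 9.** For $1\le k\le N^2$ there is a $k$-isolating list of at most $Q$ layouts, of rank $O(\ell^{13})$ and of size between $k$ and $kQ$. It can be computed deterministically in time $Q$.

*Proof.* Put $\kappa_1=\lceil\log k\rceil$. As long as $\kappa_i\ge\ell^{13}$, draw an independent map $g_i$ from Proposition 7 with parameter $\kappa_i$. Let $m_i$ be its output length and $\sigma_i$ its multiplier, and put $M_i=2^{m_i}$ and $\kappa_{i+1}=\kappa_i-m_i$. Let $r$ be the first index with $\kappa_r<\ell^{13}$. Since $m_i\ge\kappa_i/(2\ell^{12})$, we have $r=O(\ell^{13})$.

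Let $\Gamma=2^{O(\ell^2)}$ be an integer bounding all the slacks, and put
$$\Lambda=2^{\kappa_r}(4\Gamma+3)^{r-1}=2^{O(\ell^{15})}.$$
Draw $(\sigma_r,M_r)$ independently from Proposition 8, with $\gamma=\nu^{-4}/\Lambda$.

There are $2^{O(\ell^{18})}$ equally likely outcomes in all, and we list the layout of each. The multipliers are computed by the three rules of Section V-A. Each layout has size $2^{\kappa_1-\kappa_r}M_r$, which lies between $k$ and $kQ$.

Now let $|S|\le k$. Apply Proposition 7 to $S$ and $g_1$, then to each resulting fiber and $g_2$, and so on. On average at most $2r\nu^{-5}|S|\le\nu^{-4}|S|$ members are discarded. On the retained members, $(g_1,\dots,g_{r-1})$ takes each value at most $2^{\kappa_r}$ times.

If $|\sigma_i(f-f')/N|_{\mathbb T}\le1/M_i$ with $i<r$, then $g_i(f)$ and $g_i(f')$ differ by at most $2\Gamma+1$ modulo $M_i$. So, for each $f'\in S$, at most $\Lambda$ retained members $f$ satisfy this inequality for all $i<r$. Each such pair with $f\ne f'$ satisfies it for $i=r$ as well with probability at most $\gamma$.

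Hence on average at most $\gamma\Lambda|S|=\nu^{-4}|S|$ retained members fail to be isolated in $S$. Together with the discarded members, this gives at most $2\nu^{-4}|S|\le\varepsilon|S|$. ∎

**Theorem 10.** Fix $c\ge1$. There is a deterministic algorithm that, given $N$ and $K$, computes at most $KQ$ sampling times, reads the samples at those times, and outputs a $K$-sparse vector $u$, in total time $KQ$. For every $x\in\mathbb C^N$ and all sample errors of modulus at most $\zeta$,
$$\|x-u\|_1\le\Big(1+\frac1{\log N}\Big)\mathrm{tail}_K(x)+64K\zeta+N^{-c}\|x\|_1.$$

*Proof.* Apply Proposition 4 to the list of Theorem 9 with $k=4K$. Here $|\mathcal H|\le Q$ and $J^r=2^{O(\ell^{14})}$. ∎

## VI. System Design for Two Applications

### A. Basis Pursuit

Combining the designs for all sparsity levels up to $O(K)$ gives the error bound known for random Fourier samples, with no additive term.

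**Theorem 11.** One can compute deterministically, in time $KQ$, a set $\Omega\subseteq\mathbb Z_N$ of at most $KQ$ times with the following property. For every $x\in\mathbb C^N$, any vector $x^*$ of least $\ell_1$ norm that has the same samples as $x$ on $\Omega$ satisfies
$$\|x^*-x\|_2\le\mathrm{tail}_K(x)/\sqrt K.$$

*Proof.* For each power of two $j\le\min\{32K,N\}$, take the $2j$-isolating list of Theorem 9. Extend each layout in all possible ways by one coordinate from Proposition 8, with $\gamma_j=\sqrt{j/(32K)}$. Let $\Omega$ contain the times in (2), with $\tau=0$, for all the extended layouts. Level $j$ has at most $Q/\gamma_j$ layouts, each of size at most $jQ/\gamma_j$. Hence $|\Omega|\le KQ$.

Suppose that $\hat v$ vanishes on $\Omega$, and let $v_1^*\ge v_2^*\ge\cdots$ be the moduli of the entries of $v$. By Proposition 2, some frequency $f$ among the $j$ largest has $c_h(f)\le8\varepsilon\|v\|_1/j$ for some layout $h$ of level $j$. By Proposition 8, some extension $h'$ of $h$ has $c_{h'}(f)\le\gamma_jc_h(f)$. The pool value (2) at $z=\theta_{h'}(f)$ is zero. Since $G_{h'}(0)=1$, (1) gives
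$$v_j^*\le|v_f|\le c_{h'}(f)+2^{-w}\|v\|_1\le\frac{2\varepsilon\|v\|_1}{\sqrt{jK}}.$$
We use this bound for the indices in $[j,2j)$, and the trivial bound $v_i^*\le\|v\|_1/i$ for $i>32K$. This gives
$$\|v\|_2^2\le\Big(\frac{4\varepsilon^2(\nu+1)}{K}+\frac1{32K}\Big)\|v\|_1^2\le\frac{\|v\|_1^2}{16K}.\tag{7}$$

Now take $v=x^*-x$, and let $S$ index the $K$ largest entries of $x$. By (7), $\|v_S\|_1\le\|v\|_1/4$. From $\|x^*\|_1\le\|x\|_1$ we get $\|v\|_1\le2\|v_S\|_1+2\,\mathrm{tail}_K(x)$. So $\|v\|_1\le4\,\mathrm{tail}_K(x)$, and (7) finishes the proof. ∎

### B. Probabilistic Samples

As in [1], the probabilistic setting reduces to the adversarial one by a concentration bound.

**Theorem 12.** In the probabilistic setting, there are a fixed list of $KQ/p$ sample requests and a deterministic decoder, running in time $KQ/p$, with the following property. Every Boolean $x$ with at most $K$ ones is recovered exactly with probability at least $1-1/N$ over the activations.

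*Proof.* Use the design of Theorem 10. For each triple $(h,\tau,\mathbf a)$, request the corresponding time $\rho=\lceil C_0\nu/p\rceil$ times, where $C_0$ is a large constant. Average the answers and divide by $p$.

Every layout has size at least $K$, so $\alpha_{\mathbf a}\le1/K$. The error in a pool value is thus a sum of independent centered terms, each of modulus at most $1/(p\rho)$. Their total variance is at most $K\sum_{\mathbf a}\alpha_{\mathbf a}^2/(p\rho)\le1/(p\rho)$. There are at most $N^2$ pool values. By Bernstein's inequality, all their errors are at most $\zeta=1/100$ with probability at least $1-1/N$. Assume that this event occurs.

Start with $u=0$. After each pass, set $u_f=1$ if $\operatorname{Re}(u_f+\tilde v_f)>1/2$, and $u_f=0$ otherwise. Suppose that $u$ differs from $x$ in $s\le K$ places before a pass. Then $u$ has at most $2K$ nonzero entries and $\|v\|_1=s$. Apply Proposition 3 with $j=\max\{1,\lceil s/2\rceil\}$. All but at most $s/2$ entries of $v$ are estimated to within $128\varepsilon+8\zeta'<1/2$, and these entries are rounded correctly. The number of wrong entries is at least halved in each pass, so it is zero after $\nu+1$ passes. ∎

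## VII. Conclusion

Universality forces a quadratic number of Boolean tests, but we have shown that it costs little for Fourier samples, even when the design must be explicit. For every large $N$, a fixed set of $K2^{(\log\log N)^{O(1)}}$ samples allows stable recovery of all spectra, in time of the same order. The design also yields explicit partial Fourier matrices for basis pursuit, and it tolerates random activation of the tones.

The result is asymptotic, and its constants are far from practical. It improves on the quadratic schemes once $K$ exceeds a quasi-polynomial in $\log N$. We have not reduced the overhead to $(\log N)^{O(1)}$, we obtain the $\ell_2/\ell_1$ guarantee only through convex optimization, and we do not prove the restricted isometry property for these sampling sets.
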